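\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\p}{\mathfrak p}
\newcommand{\ba}{\mathfrak a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\Rb}{\overline R}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\ppt}{ppt}

\begin{document}

\title{An algorithm for computing perfectoid pure loci and centers of perfectoid purity}
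\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm that decides, at every point of residue characteristic $p$, whether a complete intersection over $\Z_p$ is perfectoid pure. It also lists the centers of perfectoid purity that lie in the special fiber.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a ring of finite type over $\Fp$, given by equations. Fedder's criterion \cite{Fed} decides by one computation with ideals whether $R$ is $F$-pure. Once a splitting has been chosen, the algorithm of Katzman and Schwede \cite{KS} lists the subvarieties compatible with it. In mixed characteristic the role of $F$-purity is played by \emph{perfectoid purity} \cite{BMPa}: the ring is required to be a pure subring of a perfectoid ring. The counterparts of compatible subvarieties are Fayolle's \emph{centers of perfectoid purity} \cite{Fay}.

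These definitions do not suggest a way to compute. In characteristic $p$ one application of Frobenius suffices, because splittings can be composed. The perfectoid algebras over $R$ come from infinite towers with no such self-similarity, and there is no evident bound on how far up one has to look. The strongest computational tool so far is a criterion of Yoshikawa for hypersurfaces \cite{Yosb}. It is a sufficient condition, and it sees the equation only modulo $p^2$. So it cannot distinguish $x^2-p^2$, which is perfectoid pure for odd $p$, from $x^2-p^3$, which is not. To our knowledge, no terminating test for perfectoid purity was known, even for hypersurfaces. We prove the following.

\begin{theorem}\label{thm.main}
There is an algorithm whose input is a prime $p$ and polynomials $f_1,\dots,f_r\in\Z[x_1,\dots,x_n]$ forming a regular sequence modulo $p$, and which computes the following for $R=\Z_p[x_1,\dots,x_n]/\langle f_1,\dots,f_r\rangle$:
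\begin{itemize}
\item[(a)] an ideal $\bar\sigma\subseteq R/p$ such that, for each prime $\p$ containing $p$, the ring $R_\p$ is perfectoid pure if and only if $\bar\sigma\not\subseteq\p$;
\item[(b)] the list of all centers of perfectoid purity that contain $p$;
\item[(c)] the exact perfectoid pure threshold of $p$ at any given prime $\p\ni p$ of the pure locus.
\end{itemize}
\end{theorem}

Nothing is assumed about $p$ or about the singularities of the generic fiber. The coefficients may also be taken in $\Z_p$, and only finitely many of their digits are read. Thus the theorem applies, locally along the special fiber, to every flat local complete intersection of finite type over $\Z_p$, ramified or not.

The algorithm works entirely with ideals of polynomial rings over $\Fp$. From the $f_i$ we write down a sequence $T_1,T_2,\dots$ of complete intersections of characteristic $p$, which approximate the tilt of a perfectoid cover of $R$. We then give a finite test certifying that a given $T_j$ already predicts the whole infinite tower correctly. The main work is to show that some $T_j$ passes the test. This follows from Theorem \ref{thm.uniform}, a uniform bound on Frobenius-nilpotent classes in the spirit of the Hartshorne--Speiser--Lyubeznik theorem, for modules that are not Artinian in general.

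\section{Notation and background}

\begin{convention}
We put $S=\Fp[x_1,\dots,x_n]$. The polynomials $f_1,\dots,f_r\in\Z_p[x]$ reduce to a regular sequence in $S$, and we set $R=\Z_p[x]/\langle f_1,\dots,f_r\rangle$ and $\Rb=R/p$. The letter $\p$ denotes a prime of $R$ containing $p$, and also the corresponding primes of $\Rb$ and $S$. Perfectoid rings are the integral ones of \cite{BS}. Fractional exponents always lie in $\Z[1/p]$, and $\cO$ is the $p$-adic completion of $\Z_p[p^{1/p^\infty}]$.
\end{convention}

\begin{definition}
(a) The ring $R_\p$ is \emph{perfectoid pure} if there is a pure ring map $R_\p\to Z$ with $Z$ perfectoid \cite{BMPa}.

(b) In that case, the \emph{perfectoid pure threshold} $\ppt(R_\p;p)$ is the supremum of those $t\ge0$ for which the map $R_\p\to Z$, $1\mapsto p^t$, is pure for some perfectoid $\cO\otimes R_\p$-algebra $Z$; cf.\ \cite{Yosa}.

(c) The prime $\p$ is a \emph{center of perfectoid purity} if $R_\p$ is perfectoid pure and every $R_\p$-linear map $Z\to\widehat{R_\p}$, from any perfectoid $R_\p$-algebra $Z$, carries $\sqrt{\p Z}$ into $\p\widehat{R_\p}$. This is the compatibility condition of \cite{Fay}, imposed at the closed point of $\Spec R_\p$.
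\end{definition}

We begin with the rings of characteristic $p$. Take new variables $u$ and $y_{i,l}$, for $1\le i\le r$ and $l\ge0$. On $\Z_p[u,x,y]$ consider the Frobenius lift
\[
\varphi(u)=u^p,\qquad \varphi(x_k)=x_k^p,\qquad \varphi(y_{i,l})=y_{i,l}^p+p\,y_{i,l+1},
\]
and the operator $\delta(c)=(\varphi(c)-c^p)/p$. Put $E=u-p$ and
\[
g_{i,l}=\delta^l(Ey_{i,0})-\delta^l(f_i)\bmod p\ \in\ \Fp[u,x,y].
\]
For instance $g_{i,0}=uy_{i,0}-f_i$ and $g_{i,1}=u^py_{i,1}-y_{i,0}^p-\delta(f_i)$.

\begin{lemma}\label{lem.shape}
For $l\ge1$ we have $g_{i,l}=u^{p^l}y_{i,l}-y_{i,l-1}^p+h_{i,l}$, where $h_{i,l}\in\Fp[u,x,y_{i,0},\dots,y_{i,l-1}]$ has degree less than $p$ in $y_{i,l-1}$.
\end{lemma}

\begin{proof}
Drop the index $i$, and give $y_l$ weight $p^l$. Then $\delta^l(Ey_0)$ is homogeneous of weight $p^l$. So it has the form $a_ly_l+b_ly_{l-1}^p+c_l$, with $a_l,b_l\in\Z[u]$ and with $c_l$ of degree less than $p$ in $y_{l-1}$ and free of $y_l$. Here $a_0=E$ and $b_0=c_0=0$. Applying $\delta$ gives $a_{l+1}=\varphi(a_l)$ and $b_{l+1}=\delta(a_l)+p^{p-1}\varphi(b_l)$. Hence, modulo $p$, we have $a_l\equiv u^{p^l}$ and $b_{l+1}\equiv\varphi^l(\delta E)\equiv-1$.
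\end{proof}

\begin{definition}
Let $B=\Fp[u,x,y]/\langle g_{i,l}: \text{all } i,l\rangle$. For $j\ge1$ let $P_j=\Fp[u,x,y_{i,l}:l<j]$. The \emph{equations of level $j$} are the $r(j+1)$ elements of $P_j$ obtained from the $g_{i,l}$ with $l\le j$ by setting every $y_{i,j}$ equal to $0$. We write $T_j$ for the quotient of $P_j$ by these equations, and $G_j$ for their product.
\end{definition}

\begin{lemma}\label{lem.free}
\begin{itemize}
\item[(a)] $B/u$ and $T_j/u$ are free $\Rb$-modules on the monomials in the $y_{i,l}$ all of whose exponents are less than $p$.
\item[(b)] $u$ is a nonzerodivisor on $B$ and on $T_j$, and $B\subseteq S[u^{\pm1}]$.
\item[(c)] $B/u^{p^j}$ is a free $T_j/u^{p^j}$-module, with a basis containing $1$.
\end{itemize}
\end{lemma}

\begin{proof}
Modulo $u$, the element $-g_{i,0}$ becomes $f_i$. For $l\ge1$, the element $-g_{i,l}$ becomes monic of degree $p$ in $y_{i,l-1}$, with coefficients involving only earlier variables. This gives (a). It also shows that $u$, followed by the $g_{i,l}$ with $l\le j$, is a regular sequence, whether or not we set $y_{i,j}=0$. Regular sequences can be permuted locally, so $u$ is a nonzerodivisor. Once $u$ is inverted, the equations of $B$ can be solved for the $y_{i,l}$, which gives (b). Modulo $u^{p^j}$, the variable $y_{i,l}$ disappears from $g_{i,l}$ for every $l\ge j$, and (c) follows.
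\end{proof}

Let $V=\Fp[u^{1/p^\infty}]$ and $B_\ell=B^{1/p^\ell}\otimes_{\Fp[u^{1/p^\ell}]}V$. The ring $B_\ell$ is free over $B^{1/p^\ell}$, with a basis containing $1$. The direct limit $B_\infty$ of the $B_\ell$ is the perfection of $B$.

Next come the Frobenius modules. Given $\p$, choose $z=z_1,\dots,z_h\in S$ mapping to a system of parameters of $\Rb_\p$. For an $S$-module or complex $M$, put
\[
H(M)=H^h_z(M\otimes_SS_\p),
\]
computed by the \v Cech complex. Since $\Rb$ is Gorenstein, $H(\Rb)$ is the injective hull of the residue field of $\Rb_\p$.

Let $M$ be one of $T_j$, $B$, $B^{1/p^\ell}$, $B_\ell$, $B_\infty$. By Lemma \ref{lem.free}, $z$ is a regular sequence on every $(M/u^a)_\p$. We put
\[
N(M)=H(M[1/u]/M),\qquad\text{so that}\qquad N(M)[u^a]=H(M/u^a).
\]
Its elements are classes $[t/(u^az^k)]$, and Frobenius acts by $F[t/(u^az^k)]=[t^p/(u^{pa}z^{pk})]$. The map $\Rb\to M/u$ turns each $\eta\in H(\Rb)$ into an element of $N(M)[u]$, which we again call $\eta$.

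An element $\xi$ of $N(B)$ or $N(T_j)$ is \emph{nilpotent} if a power of $F$ kills it. Its \emph{order} is the least $a$ with $u^a\xi=0$. The map $F$ is bijective on $N(B_\infty)$, and the kernel of $N(B)\to N(B_\infty)$ consists of the nilpotent elements.

The ring $B$ is a prismatic envelope modulo $p$, and the next statement is a case of \cite[Corollary 7.3]{BS}. We recall the argument.

\begin{proposition}\label{prop.tilt}
There is a universal perfectoid $\cO\otimes R$-algebra $R_\infty$ equipped with compatible $p$-power roots of $x_1,\dots,x_n$. It is $p$-torsion free, and $R_\infty/p=B_\infty/u$, where $p^{1/p^e}$ corresponds to $u^{1/p^e}$ and the chosen roots of $x_k$ correspond to $x_k^{1/p^e}$.
\end{proposition}

\begin{proof}
Let $Z$ be a perfectoid $\cO[x^{1/p^\infty}]$-algebra. Sending $u\mapsto[p^\flat]$ and $x_k\mapsto[x_k^\flat]$ gives a map of $\delta$-rings $\Z_p[u,x]\to W(Z^\flat)$. The image of $E$ is a nonzerodivisor, and $Z=W(Z^\flat)/E$. Hence the $f_i$ vanish in $Z$ if and only if this map extends, necessarily uniquely, to the $\delta$-ring $\Z_p[u,x,y]/\langle\delta^l(Ey_{i,0})-\delta^lf_i\rangle$.

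The functor $W$ is right adjoint to the forgetful functor from $\delta$-rings to rings. So such extensions correspond to extensions of $\Fp[u,x]\to Z^\flat$ to $B$, or equivalently to the $u$-adic completion of $B_\infty$. The untilt of this completion is therefore $R_\infty$. It is $p$-torsion free because $B_\infty$ is $u$-torsion free.
\end{proof}

\begin{corollary}\label{cor.translate}
Let $\eta$ generate the socle of $H(\Rb)$, and view it in $N(B)$.
\begin{itemize}
\item[(a)] $R_\p$ is perfectoid pure if and only if $\eta$ is not nilpotent.
\end{itemize}
If this holds, then:
\begin{itemize}
\item[(b)] $\ppt(R_\p;p)=\sup\{a/p^e: u^aF^e\eta\text{ is not nilpotent}\}$.
\item[(c)] $\p$ is a center if and only if $sF^e\eta$ is nilpotent for all $e\ge0$ and all $s\in\{u\}\cup\p$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $\cE=H^{h+1}_\p(R_\p)$ be the injective hull of the residue field of $R_\p$, so that $\cE[p]=H(\Rb)$. A map $R_\p\to Z$, $1\mapsto c$, is pure if and only if $\eta\otimes c\ne0$ in $\cE\otimes Z$. By Matlis duality, the condition defining a center says that $\sqrt{\p Z}$ kills $\eta\otimes1$.

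By Andr\'e's flatness lemma \cite[Theorem 7.14]{BS}, every perfectoid $R_\p$-algebra $Z$ has a $p$-completely faithfully flat perfectoid extension $Z'$ that is absolutely integrally closed. Then $\cE\otimes Z\to\cE\otimes Z'$ is injective, and $R_\infty$ maps to $Z'$, respecting any given roots of $p$. The ideal $\sqrt{\p Z'}$ is generated by the $p$-power roots of $p$ and, modulo $p$, by those of the elements of $\p\subseteq S$. In the other direction, the $p$-adic completion of $(R_\infty)_\p$ is a perfectoid $R_\p$-algebra \cite[Corollary 2.1.6]{CS}.

So all three conditions can be tested in $\cE\otimes R_\infty$. The $p$-torsion of this module is $H(R_\infty/p)=N(B_\infty)[u]$. Finally, $s^{1/p^e}\eta$ vanishes in $N(B_\infty)$ if and only if $sF^e\eta$ is nilpotent in $N(B)$.
\end{proof}

Our last task in this section is to translate statements about $N(T_j)$ into statements about ideals, as Fedder does. Fix $j$ and write $P=P_j$ and $G=G_j$. For an ideal $I\subseteq P$, let $I^{[1/p]}$ be the smallest ideal $\mathfrak c$ with $I\subseteq\mathfrak c^{[p]}$ \cite{BMS,Kat}. Define
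\[
K_b(I)=(u^bG^{p-1}I)^{[1/p]}\qquad(0\le b\le p-1).
\]
Let $\rho:P\to\Rb$ be the $S$-linear map that passes to $T_j/u$ and takes the coefficient of $\prod y_{i,l}^{p-1}$ in the basis of Lemma \ref{lem.free}(a).

\begin{lemma}\label{lem.fedder}
Let $I\subseteq P$ be an ideal, $\xi\in N(T_j)$ and $\eta\in H(\Rb)$.
\begin{itemize}
\item[(a)] $I\cdot u^bF\xi=0$ if and only if $K_b(I)\,\xi=0$.
\item[(b)] $I\eta=0$ in $N(T_j)$ if and only if $\rho(I)\,\eta=0$ in $H(\Rb)$.
\item[(c)] If $a=b_0+b_1p+\dots+b_{e-1}p^{e-1}$ with $0\le b_i<p$, then $I\cdot u^aF^e\eta=0$ if and only if $\rho(K_{b_{e-1}}\cdots K_{b_0}I)\,\eta=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Write $\xi=[t/(u^az^k)]$. Let $\mathfrak c\subseteq P\otimes_SS_\p$ be generated by $u^a,z_1^k,\dots,z_h^k$ and the equations of level $j$. These elements form a regular sequence. So the annihilator of $\xi$ is $\mathfrak c:t$, and that of $F\xi$ is $\mathfrak c^{[p]}:G^{p-1}t^p$. Since Frobenius is flat on $P$, the latter ideal equals $(\mathfrak c:t)^{[p]}:G^{p-1}$. The claim follows.

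(b) The ring $T_j/u$ is obtained from $\Rb$ by successively adjoining roots of monic polynomials. Hence $\rho$ generates $\Hom_{\Rb}(T_j/u,\Rb)$ as a $T_j/u$-module. So an ideal of $(T_j/u)_\p$ lies in $\langle z_1^k,\dots,z_h^k\rangle$ exactly when its image under $\rho$ does. Apply this to $tI$, where $\eta=[t/z^k]$.

(c) Apply (a) $e$ times, and then (b).
\end{proof}

\begin{lemma}\label{lem.degree}
If $I$ is generated in degrees at most $\Delta$, and $\Delta\ge\deg G+1$, then so is $K_b(I)$. Every ideal with $K_0(I)=I$ is generated in degrees at most $\deg G+1$.
\end{lemma}

\begin{proof}
The operation $I\mapsto I^{[1/p]}$ divides the degrees of generators by $p$ \cite{BMS}. So if $I$ is generated in degrees at most $d$, then $K_b(I)$ is generated in degrees at most $(d+(p-1)(\deg G+1))/p$.
\end{proof}

Since $\Fp$ is finite, only finitely many ideals of $P$ are generated in degrees at most $\Delta$.

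\section{The statement of the algorithm}\label{sec.alg}

The algorithm searches for a level $j$ at which $T_j$ can be trusted, and then computes in $T_j$. Lemma \ref{lem.free}(c) lets us compare $N(T_j)$ with $N(B)$ only on elements of bounded order, while the order of $F^e\eta$ may grow like $p^e$. The test in Step (3) guarantees that Frobenius never kills the part of $F^e\eta$ that lies within this bounded range. Start with $j=1$.

\medskip
\begin{itemize}
\item[(1)] Compute the equations of level $j$, which determine the operators $K_b$ and $\rho$. Put $w=p^{j-1}-1$.
\item[(2)] Begin with the pair of ideals $(\langle u^w\rangle,K_0\langle u^w\rangle)$. Apply the operations $(I,I')\mapsto(K_bI,K_bI')$, for $0\le b\le p-1$, until no new pair appears.
\item[(3)] If $\rho(I)\not\subseteq\rho(I')$ for one of these pairs, replace $j$ by $j+1$ and return to (1). We will show that this happens only finitely many times.
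\item[(4)] Otherwise, compute the chain $\langle1\rangle\supseteq K_0\langle1\rangle\supseteq K_0^2\langle1\rangle\supseteq\cdots$ until two consecutive terms agree, and call the stable value $\sigma$. Output $\bar\sigma=\rho(\sigma)$. Its vanishing locus is the set of primes $\p\ni p$ at which $R$ is not perfectoid pure.
\end{itemize}
\medskip

Steps (2) and (4) are finite by Lemma \ref{lem.degree}.

\section{The proof that the algorithm works}

We first show that the output is correct, and then that the algorithm stops. For $\eta\in H(\Rb)$, consider the following condition, in $N(T_j)$ or in $N(B)$:
\begin{equation}\tag{$*_w$}
\text{for all }e,a\ge0,\text{ the element }\xi=u^aF^e\eta\text{ satisfies}\quad u^wF\xi=0\ \Longrightarrow\ u^w\xi=0.
\end{equation}
It depends only on the orders of the elements $F^e\eta$.

\begin{lemma}\label{lem.test}
Level $j$ passes the test in Step (3) if and only if $(*_w)$ holds in $N(T_j)$ for all $\p$ and all $\eta\in H(\Rb)$.
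\end{lemma}

\begin{proof}
If $a\ge p^e$ then $\xi=0$, so we may assume $a<p^e$. Let $(I,I')$ be the pair obtained from the initial one by applying $K_{b_0},\dots,K_{b_{e-1}}$, where the $b_i$ are the digits of $a$. By Lemma \ref{lem.fedder}, we have $u^w\xi=0$ if and only if $\rho(I)\eta=0$, and $u^wF\xi=0$ if and only if $\rho(I')\eta=0$. By Matlis duality, the second condition implies the first for all $\p$ and $\eta$ exactly when $\rho(I)\subseteq\rho(I')$.
\end{proof}

Put $m=w+1=p^{j-1}$. Lemma \ref{lem.free}(c) gives an injective $S[u]$-linear map
\[
\iota:N(T_j)[u^{pm}]\longrightarrow N(B)[u^{pm}].
\]
It commutes with $F$ on $N(T_j)[u^m]$, and it sends $\eta$ to $\eta$.

\begin{lemma}\label{lem.compare}
Suppose that $(*_w)$ holds for $\eta$ in one of $N(T_j)$ and $N(B)$. Then for every $e$, the element $F^e\eta$ has the same order $o_e$ in both modules. In particular $(*_w)$ holds in both. Moreover the numbers $A_e=\max(0,o_e-m)$ satisfy $A_{e+1}\ge pA_e$, and $\iota(u^{A_e}F^e\eta)=u^{A_e}F^e\eta$.
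\end{lemma}

\begin{proof}
Define $o_e$ and $A_e$ using the module in which $(*_w)$ holds. If $A_e>0$, then $\xi=u^{A_e}F^e\eta$ has order $w+1$. So $u^wF\xi\ne0$, which means $o_{e+1}\ge pA_e+m$. Thus $A_{e+1}\ge pA_e$ in all cases.

Let $\xi_e\in N(T_j)$ and $\xi_e'\in N(B)$ both be given by the expression $u^{A_e}F^e\eta$. We claim that $u^m\xi_e=0$ and $\iota\xi_e=\xi_e'$. This holds for $e=0$, since $A_0=0$. If it holds for $e$, then
\[
\xi_{e+1}=u^{A_{e+1}-pA_e}F\xi_e
\]
lies in the domain of $\iota$ and maps to $\xi'_{e+1}$. One of $\xi_{e+1}$ and $\xi'_{e+1}$ is killed by $u^m$, so both are, by injectivity. This proves the claim.

Hence $\xi_e$ and $\xi_e'$ have the same order, and they are nonzero when $A_e>0$. Adding $A_e$ to this order gives the order of $F^e\eta$ in either module.
\end{proof}

\begin{proposition}\label{prop.correct}
Suppose that level $j$ passes the test. Then $u^aF^e\eta$ is nilpotent in $N(B)$ if and only if $\sigma\cdot u^aF^e\eta=0$ in $N(T_j)$. In particular, the output of Step (4) is correct.
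\end{proposition}

\begin{proof}
Nilpotence of $u^aF^e\eta$ depends only on the orders $o_{e+i}$, so by Lemmas \ref{lem.test} and \ref{lem.compare} it can be tested in $N(T_j)$. There $F^i\xi=0$ if and only if $(K_0^i\langle1\rangle)\,\xi=0$, by Lemma \ref{lem.fedder}(a). This gives the first statement. If $\eta$ generates the socle, it is therefore nilpotent if and only if $\bar\sigma\eta=0$, that is, if and only if $\bar\sigma\subseteq\p$. Now apply Corollary \ref{cor.translate}(a).
\end{proof}

Termination rests on the following result.

\begin{theorem}\label{thm.uniform}
There is an integer $C$, depending only on $p$ and the $f_i$, with the following property. For every $\p$, every $\eta\in H(\Rb)$ and all integers $e,a\ge0$, if $u^aF^e\eta$ is nilpotent in $N(B)$, then $u^{a+C}F^e\eta=0$.
\end{theorem}

\begin{corollary}\label{cor.stop}
Every sufficiently large $j$ passes the test in Step (3).
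\end{corollary}

\begin{proof}
Let $\xi=u^aF^e\eta\in N(B)$ satisfy $u^wF\xi=0$. Then $F$ kills $u^{\lceil w/p\rceil}\xi$, so $u^{\lceil w/p\rceil+C}\xi=0$. Hence $(*_w)$ holds in $N(B)$, for all $\p$ and $\eta$, as soon as $\lceil w/p\rceil+C\le w$. Now apply Lemmas \ref{lem.compare} and \ref{lem.test}.
\end{proof}

Here is the idea of the proof of Theorem \ref{thm.uniform}. The classes $F^e\eta$ do not depend on the choice of roots of the $x_k$, so they descend to a complex with almost finitely presented cohomology. Up to a small power of $u$, the map from this complex to $B_\infty/u$ factors through a single $B_\ell/u$. The loss of that small power has to be paid at every application of Frobenius. We pay for it in advance, by dividing the initial class by a small power of $u$.

Let $\Lambda=(V/u)[x]=(\cO/p)[x]$. This ring is coherent, being a direct limit of Noetherian rings along flat maps. The word \emph{almost} refers to the ideal $\langle u^{1/p^\infty}\rangle$. Thus a module is almost finitely presented if, for every $\varepsilon>0$, it receives a map from a finitely presented module with kernel and cokernel killed by $u^\varepsilon$. We use the following theorem of Zavyalov.

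\begin{theorem}[{\cite[Theorem 1.4.1]{Zav}}]\label{thm.zav}
Let $\Spf A$ be an admissible formal scheme over the ring of integers of a $p$-adic perfectoid field, and let $X$ be its generic fiber. Then each $H^i(X^\diamondsuit_v,\cO^+/p)$ is an almost coherent, and so almost finitely presented, $A/p$-module.
\end{theorem}

Let $Z^k$ be the coproduct of $k+1$ copies of $R_\infty$ among perfectoid $\cO\otimes R$-algebras. This is the ring $R_\infty$ attached to another presentation of $R$: the variables are $x^{(0)},\dots,x^{(k)}$, and the equations are $f_i(x^{(0)})$ and $x_s^{(i)}-x_s^{(0)}$. So Lemma \ref{lem.free} and Proposition \ref{prop.tilt} apply to $Z^k$. The $Z^k$ form a cosimplicial ring. For $a\in\{1/p,1\}$, define the complex of $\Lambda$-modules
\[
Q_a=\tau^{\le n}(Z^\bullet/p^a).
\]
Projection to degree $0$ gives $\alpha_a:Q_a\to B_\infty/u^a$. Multiplication by $u^{1-1/p}$ gives $\mu:Q_{1/p}\to Q_1$, and Frobenius gives an isomorphism $\phi:Q_{1/p}\to F_*Q_1$. We use the same letters $\mu$ and $\phi$ for the corresponding maps out of $B_\ell/u^{1/p}$.

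Fix $\gamma=p^{-3}$ and $b=p^{-2}+\gamma$, and note that $b\le1/p$. Let $L=S^{1/p^2}\otimes_{\Fp}V/u^b$, a finitely presented $\Lambda$-module. Let $\nu:L\to B_2/u^{1/p}$ be multiplication by $u^{1/p-b}$.

\begin{lemma}\label{lem.descent}
\begin{itemize}
\item[(a)] The cohomology modules of $Q_1$ and $Q_{1/p}$ are almost finitely presented.
\item[(b)] For every $\p$, the map $\alpha_1$ identifies $H(Q_1)$ with a $V$-submodule $\cG\subseteq N(B_\infty)[u]$. The map $\mu$ identifies $H(Q_{1/p})$ with $\cG[u^{1/p}]$, and $\phi$ induces $F:\cG[u^{1/p}]\to\cG$.
\item[(c)] There is a map $\lambda:L\to Q_{1/p}$ such that $\alpha_{1/p}\lambda$ is the map induced by $\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $A$ be the $p$-adic completion of $\cO\otimes R$, and let $X$ be the generic fiber of $\Spf A$. Compatible roots of the $x_k$ exist $v$-locally. So the affinoid perfectoid space $\Spa(Z^0[1/p])$ is a $v$-cover of $X^\diamondsuit$, and by the universal property its \v Cech nerve is $\Spa(Z^\bullet[1/p])$. The sheaf $\cO^+/p$ is almost acyclic on $\Spa(Z^k[1/p])$, with sections almost equal to $Z^k/p$ \cite[Proposition 8.8]{Sch}. Hence $Z^\bullet/p$ almost computes $R\Gamma(X^\diamondsuit_v,\cO^+/p)$. Since $A/p=\Lambda/\langle f_1,\dots,f_r\rangle$, Theorem \ref{thm.zav} gives the claim for $Q_1$. The claim for $Q_{1/p}$ follows via $\phi$, because Frobenius makes $\Lambda$ a finite free module over $\Lambda/u^{1/p}$.

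(b) Since $h\le n$, the truncation does not affect $H(Q_a)$. The sequence $z$ is regular on every $(Z^k/p^a)_\p$, so the \v Cech cohomology of these modules is concentrated in degree $h$. Therefore
\[
H(Q_a)=\ker\big(H(Z^0/p^a)\to H(Z^1/p^a)\big).
\]
The claims follow, as $H(Z^1/p^{1/p})\to H(Z^1/p)$ is injective.

(c) We must show that the two maps $S^{1/p^2}\to Z^1/p^b$ agree. Let $B'$ be the ring $B$ for the presentation that gives $Z^1$, and consider its equation $f'=x_s^{(1)}-x_s^{(0)}$. The polynomial $\delta(f')$ is divisible by $f'$. In $B'$ we have $uy_0=f'$ and $u^py_1-y_0^p=\delta(f')$, so $y_0^p\in uB'$. Hence $f'\in u^{1+1/p}B'_\infty$, and $(f')^{1/p^2}\in u^bB'_\infty$, as required.
\end{proof}

\begin{lemma}\label{lem.compact}
Let $Q$ be a bounded complex of $\Lambda$-modules with almost finitely presented cohomology, and let $(M_\ell)$ be a direct system of $\Lambda$-modules. Then
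\[
\varinjlim\Hom_{D(\Lambda)}(Q,M_\ell)\longrightarrow\Hom_{D(\Lambda)}(Q,\varinjlim M_\ell)
\]
has kernel and cokernel killed by every $u^\varepsilon$ with $\varepsilon>0$.
\end{lemma}

\begin{proof}
We prove this for all shifts of $Q$ at once. By induction on the amplitude and the five lemma, we may assume that $Q$ is a shift of a module. Approximating that module up to an arbitrarily small power of $u$, we may assume that it is finitely presented. It then has a resolution by finite free modules, since $\Lambda$ is coherent, and the map is bijective.
\end{proof}

\begin{proposition}\label{prop.lift}
There are $\ell\ge2$ and maps $\beta_a:Q_a\to B_\ell/u^a$ in $D(\Lambda)$, for $a\in\{1/p,1\}$, such that
\[
\beta_1\mu=\mu\beta_{1/p},\qquad
\phi\beta_{1/p}=F_*(u^{(p-1)\gamma}\beta_1)\,\phi,\qquad
\beta_{1/p}\lambda=u^\gamma\nu.
\]
\end{proposition}

\begin{proof}
Put $\varepsilon=\gamma/p$. By Lemma \ref{lem.compact}, for some $\ell$ the maps $u^\varepsilon\alpha_a$ lift to maps $\beta_a':Q_a\to B_\ell/u^a$. After passing to $B_\infty$, the $\beta'_a$ satisfy the three identities with $\varepsilon$ in place of $\gamma$.

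Apply Lemma \ref{lem.compact} again, now to the systems $B_\ell/u$, $F_*(B_\ell/u)$ and $B_\ell/u^{1/p}$. After enlarging $\ell$, these identities hold at level $\ell$ once both sides are precomposed with $u^{\gamma-\varepsilon}$. Since $\phi\circ u^{\gamma-\varepsilon}=F_*(u^{p(\gamma-\varepsilon)})\circ\phi$, the maps $\beta_a=u^{\gamma-\varepsilon}\beta_a'$ have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.uniform}]
Take $\ell$ from Proposition \ref{prop.lift}; it does not depend on $\p$. Put $q=p^\ell$ and $C=q/p$. Fix $\p$ and apply $H$ to the maps $\beta_a$. By Lemma \ref{lem.descent}(b), we get a $V$-linear map $\beta:\cG\to N(B_\ell)$ with
\begin{equation}\label{eq.equiv}
F\beta(g)=u^{(p-1)\gamma}\beta(Fg)\qquad\text{for all }g\in\cG[u^{1/p}].
\end{equation}

Multiplying $\eta$ by an element of $S\setminus\p$ changes nothing, so we may write $\eta=[t/z^k]$ with $t\in S$. Define
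\[
\xi=\Big[\frac{t^{1/p^2}}{u^{1/p^2}z^{k/p^2}}\Big]\in N(B^{1/p^2}),\qquad
\theta=\Big[\frac{t^{1/p^2}}{u^{b}z^{k/p^2}}\Big]\in N(B_2),
\]
and use the same letters for their images at higher levels. Then $u^\gamma\theta=\xi$, and $\theta$ comes from $H(L)$ via $\nu$. By Lemma \ref{lem.descent}(c) and Proposition \ref{prop.lift},
\[
\theta\in\cG[u^{1/p}]\qquad\text{and}\qquad\beta(\theta)=\xi\ \text{ in }N(B_\ell).
\]

Suppose now that $u^aF^{e'}\eta$ is nilpotent. If $e'<\ell$, then $u^C$ kills $F^{e'}\eta$ and we are done. Otherwise put $e=e'-\ell+2$ and $A=a/q$. Raising to the $q$-th power gives an isomorphism $N(B^{1/q})\cong N(B)$ that sends $u^AF^e\xi$ to $u^aF^{e'}\eta$. So $u^AF^e\xi$ vanishes in $N(B_\infty)$. Since $F$ is bijective there, we have $u^c\xi=0$ in $N(B_\infty)$ for $c=\min(A/p^e,\,p^{-2})$. For $i\ge0$ put
\[
A_i=\max\big(0,\ p^ic+\gamma-1/p\big),\qquad
\theta_i=u^{A_i+(p^i-1)\gamma}F^i\theta\in N(B_\infty).
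\]
Because $c+\gamma\le b\le1/p$, we have $A_0=0$ and $\theta_0=\theta$. Because $\gamma\le1/p$, we have $A_{i+1}\ge pA_i$ and $A_e\le A$. Moreover $u^{c+\gamma}\theta=0$ in $N(B_\infty)$, and
\[
1/p+A_i+(p^i-1)\gamma\ge p^i(c+\gamma),
\]
so $u^{1/p}\theta_i=0$. Finally,
\[
\theta_{i+1}=u^{A_{i+1}-pA_i}\cdot u^{(p-1)\gamma}F\theta_i.
\]
By induction, every $\theta_i$ lies in $\cG[u^{1/p}]$. Then \eqref{eq.equiv} gives $\beta(\theta_{i+1})=u^{A_{i+1}-pA_i}F\beta(\theta_i)$, and therefore
\[
\beta(\theta_e)=u^{A_e}F^e\xi\qquad\text{in }N(B_\ell).
\]
The left side is killed by $u^{1/p}$. So $u^{A+1/p}F^e\xi=0$ in $N(B_\ell)$, and hence in its submodule $N(B^{1/q})$. Raising to the $q$-th power gives $u^{a+C}F^{e'}\eta=0$.
\end{proof}

Proposition \ref{prop.correct} and Corollary \ref{cor.stop} together prove Theorem \ref{thm.main}(a).

\section{A more general algorithm}

The level $j$ found in Section \ref{sec.alg} also determines the centers and the thresholds. We keep this $j$, together with $\sigma$ and $\bar\sigma$. Two further steps are needed.

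\medskip
\begin{itemize}
\item[(5)] List the ideals $I\subseteq P$ with $K_0(I)=I$, and the minimal primes $\p$ of the ideals $\rho(I)$. Discard those primes that contain $\bar\sigma$. For each remaining $\p$, put $\ba=\langle u\rangle+\p P$ and compute the stable value $I_\p$ of the chain
\[
\ba\sigma\subseteq K_0(\ba\sigma)\subseteq K_0^2(\ba\sigma)\subseteq\cdots.
\]
Output $\p$ if $\rho(I_\p)\subseteq\p$. The output is the list of all centers containing $p$.
\item[(6)] For $t=a/p^e\in[0,1)$, where $a$ has digits $b_0,\dots,b_{e-1}$, put $M(t)=K_{b_{e-1}}\cdots K_{b_0}\sigma$. Compute the number $s$ of distinct ideals $M(t)$. Given $\p\not\supseteq\bar\sigma$, output $\sup\{t:\rho(M(t))\not\subseteq\p\}$. This equals $\ppt(R_\p;p)$, and it is a fraction in $[0,1]$ with denominator $p^{i'}-p^i$ for some $0\le i<i'\le s$. It is found by testing one value of $t$ between each two consecutive such fractions.
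\end{itemize}
\medskip

The list of ideals in Step (5) and the set of ideals in Step (6) are finite and computable, by Lemma \ref{lem.degree}. The next two lemmas complete the proof of Theorem \ref{thm.main}. In both, $\eta$ generates the socle of $H(\Rb)$.

\begin{lemma}
Step (5) outputs exactly the centers of perfectoid purity that contain $p$.
\end{lemma}

\begin{proof}
Let $\p\not\supseteq\bar\sigma$ be any prime. The chain ascends, because $K_0(\ba\sigma)\supseteq K_0(\ba^{[p]}\sigma)=\ba K_0(\sigma)=\ba\sigma$. So $I_\p$ exists, and $K_0(I_\p)=I_\p$.

We first show that the condition of Corollary \ref{cor.translate}(c) holds in $N(B)$ if and only if it holds in $N(T_j)$. Suppose it holds in one of them, and use the notation of Lemma \ref{lem.compare}. If $A_e\ge1$ for some $e$, then $A_{e+i}\ge p^i$ for all $i$. This gives $F^i(uF^e\eta)\ne0$ for all $i$, a contradiction. So every $A_e$ is $0$, and $\iota(F^e\eta)=F^e\eta$ for all $e$. For $s'\in\{u\}\cup\p$, the injective map $\iota$ then matches the elements $F^i(s'F^e\eta)=(s')^{p^i}F^{e+i}\eta$ of the two modules. So the condition holds in both.

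In $N(T_j)$ the condition says that $\ba\sigma\cdot F^e\eta=0$ for all $e$. By Lemma \ref{lem.fedder}(c), this means $\rho(I_\p)\subseteq\p$.

It remains to see that every center occurs among the candidates. If $\p$ is a center, then $\p\bar\sigma\subseteq\rho(I_\p)\subseteq\p$ and $\bar\sigma\not\subseteq\p$. So $\p$ is a minimal prime of $\rho(I_\p)$.
\end{proof}

\begin{lemma}
The assertions in Step (6) hold.
\end{lemma}

\begin{proof}
The ideal $M(t)$ is well defined because $K_0\sigma=\sigma$. It equals $(u^aG^{p^e-1}\sigma)^{[1/p^e]}$, so it decreases as $t$ grows. By Proposition \ref{prop.correct} and Lemma \ref{lem.fedder}(c), the element $u^aF^e\eta\in N(B)$ is nilpotent if and only if $\rho(M(t))\subseteq\p$. Corollary \ref{cor.translate}(b) now gives the formula for the threshold.

To bound the denominator we argue as in \cite{BMS}. Call a real number in $(0,1)$ a \emph{jump} if $M$ is not constant near it. There are at most $s-1$ jumps, and the threshold is a jump, or $0$, or $1$. Since $M((b_0+t)/p)=K_{b_0}M(t)$ for $0\le b_0<p$, the set consisting of $0$ and the jumps is stable under multiplication by $p$ modulo $1$. So each jump $t$ satisfies $p^it\equiv p^{i'}t \pmod 1$ for some $0\le i<i'\le s$.
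\end{proof}

When the generic fiber is smooth, Step (6) also decides the $p$-almost splinter property of \cite{BMPb}.

\begin{corollary}
Suppose that $R[1/p]$ is regular, that $\cO\otimes R$ is a domain, and that $\p$ is maximal. Then the map $R_\p\to(R^+)_\p$, $1\mapsto p^\varepsilon$, is pure for some $\varepsilon>0$ if and only if $R_\p$ is perfectoid pure and $\ppt(R_\p;p)>0$. In particular, this property is decidable.
\end{corollary}

\begin{proof}
One direction holds because the $p$-adic completion of $(R^+)_\p$ is perfectoid. For the other, put $d=\dim R_\p$ and $R'=\cO\otimes R$. Apply \cite[Theorem C]{BMPb} to a projective closure of $\Spec R$ and the regular open set $\Spec R'[1/p]$. It says that the maps from $H^d_\p(R')$ to $H^d_\p(R'^+)$ and to $H^d_\p(R'_{\rm perfd})$ have almost the same kernel. If the threshold is positive, then some $p^\varepsilon\eta$ is nonzero in $H^d_\p(R_\infty)$, and so in $H^d_\p(R'_{\rm perfd})$. Hence $p^{\varepsilon/p}\eta$ is nonzero in $H^d_\p(R'^+)$, and so in $H^d_\p(R^+)$.
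\end{proof}

\section{Further remarks}

\subsection{Notes on implementation and complexity}

Steps (1)--(4) need only integer polynomial arithmetic, Frobenius roots and ideal membership. Step (5) also needs minimal primes, and its list of fixed ideals can be found by exhaustive search; see \cite{BK} for an algorithm designed for such ideals. We have not implemented the algorithm. The polynomial $\delta^j(f_i)$ can have degree $p^j\deg f_i$, so we expect it to be practical only for small $j$.

Our use of Theorem \ref{thm.zav} gives no formula for the level at which the algorithm stops. A bound can nevertheless be computed.

\begin{corollary}
If the algorithm stops at level $j$, then it gives the same output for all equations congruent to the $f_i$ modulo $p^{j+1}$. Given $p$, $n$, $r$ and $d$, one can compute $j_0$ such that it stops by level $j_0$ for all inputs of degree at most $d$.
\end{corollary}

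\begin{proof}
The reduction of $\delta^l(f_i)$ modulo $p$ depends only on $f_i$ modulo $p^{l+1}$, which gives the first claim. The inputs of degree at most $d$ with coefficients in $\Z_p$ form a compact set. By the first claim and Corollary \ref{cor.stop}, a uniform $j_0$ exists. To find it, try $j_0=1,2,\dots$ on the finitely many inputs modulo $p^{j_0+1}$.
\end{proof}

Three problems are not solved here. We do not treat rings that are not complete intersections: both Lemma \ref{lem.free} and Lemma \ref{lem.descent}(b) use that hypothesis. We do not compute the centers that do not contain $p$. And we do not compute the test ideal of \cite{BMPb} in general.

\subsection{Connections with previous work}

The operators $K_b$ and the degree bound for them come from \cite{BMS,Kat}, and they are the basic operations in \cite{KS}. The ascending chain in Step (5) is the one used in \cite{Kat,KS} to find the smallest compatible ideal containing a given one. The stabilization in Step (4) is the dual form of the Hartshorne--Speiser--Lyubeznik theorem \cite{HS,Lyu} for the ring $T_j$.

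The description of $R_\infty$ by prismatic envelopes is due to Bhatt and Scholze \cite{BS}. That a single perfectoid algebra tests purity, and that the perfectoidization of a complete intersection is Cohen--Macaulay, were proved in \cite{BMPa}. Almost coherence was first combined with Frobenius to control local cohomology in Bhatt's work \cite{Bha}; see also \cite{BMPb}. The principle behind Lemma \ref{lem.compare}, that a Frobenius module of bounded height can be studied to finite precision, is familiar from the theory of Breuil--Kisin modules.

The closest computational results are those of Yoshikawa \cite{Yosa,Yosb}. For a hypersurface $f$, the splitting-order sequence of \cite{Yosb} is built from $f$ and $\delta(f)$, which are the data entering our $T_1$. When all its entries are at most $p-1$, he proves purity and reads off the threshold, which is then rational. Takamatsu and Yoshikawa \cite{TY} compute these thresholds for lifts of rational double points. The new ingredients here are the higher levels $T_j$, the stopping test, and Theorem \ref{thm.uniform}. Together they give a criterion that is both necessary and sufficient.

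\section{The algorithm in action}

Our first example recovers the case in which the special fiber is already $F$-pure.

\begin{example}
Suppose that $\Rb$ is $F$-pure, and let $\eta\ne0$. In $N(T_1)[u]=H(T_1/u)$, the element $u^{p^e-1}F^e\eta$ is the image of the $e$-th Frobenius iterate of $\eta$ in $H(\Rb)$, so it is nonzero. Hence $F^e\eta$ has order $p^e$, and $(*_0)$ holds. The algorithm stops at $j=1$ with $\bar\sigma=\langle1\rangle$. The threshold is $1$ everywhere, and no center contains $p$.
\end{example}

The next example shows that the higher levels are needed.

\begin{example}
Let $p$ be odd, and let $f=x^2-p^k$ with $k\in\{1,2,3\}$. Then $\Rb=\Fp[x]/\langle x^2\rangle$ and $h=0$, and the socle class is $\eta=[x/u]$. A unit of $\Rb$ gives a class whose $e$-th iterate has order $p^e$, so only $\eta$ matters for the test. The equations give
\[
uy_0=x^2,\qquad u^py_1-y_0^p=\delta(f),\qquad y_1^p\equiv-\delta^2(f)\pmod u.
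\]
Write $q=p^e$. The first equation gives $F^e\eta=[xy_0^{(q-1)/2}/u^{(q+1)/2}]$.

For $k=1$ we have $\delta(f)\equiv-1\pmod p$, so $y_0$ is a unit in $T_1$. Then $F^e\eta$ has order $(q+1)/2$, and $(*_0)$ holds. The algorithm stops at $j=1$. It reports that $R$ is perfectoid pure with threshold $1/2$.

For $k=2,3$ we have $\delta(f)\equiv0\pmod p$, so $y_0^p=0$ in $T_1$. Then $F\eta\ne0$ but $F^2\eta=0$, and level $1$ fails the test. In $T_2$ we have $(x/u)^{2p}=y_1$, so
\[
F^e\eta=y_1^{(q/p-1)/2}F\eta\qquad(e\ge1),
\]
and $F\eta$ has order $(p+1)/2$. This is at most $w=p-1$, so level $2$ passes. The two cases now separate.

If $k=2$, then $\delta^2(f)\equiv-1\pmod p$, so $y_1$ is a unit modulo $u$. Every $F^e\eta$ with $e\ge1$ has order $(p+1)/2$. The ring is perfectoid pure with threshold $0$, and $\langle p,x\rangle$ is a center.

If $k=3$, then $\delta^2(f)\equiv0\pmod p$, so $y_1$ is nilpotent modulo $u$. Then $F^e\eta=0$ for large $e$, and the ring is not perfectoid pure.
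\end{example}

\end{document}
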